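\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\newtheorem{corollaryalph}[theoremalph]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\per}{\operatorname{Per}}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{$C^r$-Chain connecting lemma for partially hyperbolic dynamics with oriented center bundles}
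\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the $C^r$-connecting lemma for pseudo orbits, $1\le r\le\infty$, for partially hyperbolic diffeomorphisms whose center has a dominated splitting into any number of line bundles with invariant orientations. Dynamical coherence is not assumed, and for chain closing the splitting is needed only over the chain recurrence class concerned. An $\eps$-pseudo orbit is replaced by a true orbit of the same length, at a cost linear in $\eps$. We also connect invariant manifolds of periodic orbits. Consequently, $C^r$-generically in this setting, periodic points are dense in the chain recurrent set, chain recurrence classes with periodic points are homoclinic classes, and chain transitivity implies topological mixing. For a one-dimensional center with no invariant orientation we obtain a partial result.
\end{abstract}

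\section{Introduction}

Much of what is known about typical diffeomorphisms rests on a few perturbation lemmas, each of which turns an approximate orbit into a true one. In the $C^1$-topology these include Pugh's closing lemma~\cite{Pugh}, Hayashi's connecting lemma~\cite{Hayashi}, and the connecting lemma for pseudo orbits of Bonatti and Crovisier~\cite{BC}. An example of Gutierrez~\cite{Gutierrez} shows that local perturbations need not suffice in the $C^2$-topology. Smooth closing lemmas are known only in special settings, such as Hamiltonian surface diffeomorphisms~\cite{AI}.

Let $M$ be a closed connected Riemannian manifold, $r\in\N\cup\{\infty\}$ with $r\ge1$, and $f\in\diff^r(M)$. An \emph{$\eps$-pseudo orbit of length $n\geq1$} is a sequence $x_0,\dots,x_n$ with $d(f(x_i),x_{i+1})\le\eps$ for $0\le i<n$. It is \emph{closed} if $x_n=x_0$. We write $x\dashv y$ if there are $\eps$-pseudo orbits from $x$ to $y$ for all $\eps>0$. We write $x\prec y$ if every neighborhood of $x$ has a positive iterate meeting any given neighborhood of $y$. The chain recurrent set is $\CR(f)=\{x\colon x\dashv x\}$, and the \emph{chain recurrence class} of $x\in\CR(f)$ is $C(x)=\{y\colon x\dashv y\dashv x\}$. A point is \emph{$C^r$-closable} if it is periodic for arbitrarily $C^r$-small perturbations of $f$.

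For partially hyperbolic diffeomorphisms with one-dimensional center, Gan and Shi~\cite{GS} proved that every non-wandering point is $C^r$-closable. They asked whether the $C^r$-connecting and $C^r$-chain connecting lemmas hold as well~\cite[Problem 2]{GS}. Shi and Wang~\cite{SW} treated pseudo orbits under two more hypotheses: $Df$ preserves an orientation of the center, and $f$ is dynamically coherent. If $x\dashv y$, they join any neighborhoods of $x$ and $y$ by an orbit of a $C^r$-small perturbation, and the orbit can be taken periodic if $x=y$. Adding plaque expansiveness, they deduce that $C^r$-generically $\CR(f)=\overline{\per(f)}$ and chain transitivity implies transitivity. These are the strongest results on the question that we know. Their proofs follow invariant center curves.

We give an argument that uses no center curves. It applies in the following setting.

\begin{notation}\label{Notation}
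Let $\Lambda$ be a compact $f$-invariant set. It is \emph{chain convex} if $x,y\in\Lambda$ and $x\dashv z\dashv y$ imply $z\in\Lambda$. For example, $M$ and all chain recurrence classes are chain convex. An \emph{oriented splitting} over $\Lambda$ is a continuous $Df$-invariant splitting
\[
T_\Lambda M=E^s\oplus E^c_1\oplus\cdots\oplus E^c_k\oplus E^u,\qquad k\ge1,\quad \dim E^c_j=1,
\]
into bundles of constant dimension, where $E^s$ and $E^u$ may be zero, such that:
\begin{itemize}
\item[(a)] for some $N\ge1$ we have $\|Df^N|_{E^s}\|\le\frac12$, $\|Df^{-N}|_{E^u}\|\le\frac12$, and $\|Df^Nv\|\le\frac12\|Df^Nv'\|$ whenever $v,v'$ are unit vectors at one point and the bundle of $v$ precedes that of $v'$;
\item[(b)] each $E^c_j$ has a continuous orientation preserved by $Df$.
\end{itemize}
\end{notation}

Property (a) is common: $C^1$-generically among diffeomorphisms far from homoclinic tangencies, each chain recurrence class has such a splitting or is hyperbolic~\cite{CSY}.

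Let $e_j$ be the positive unit section of $E^c_j$. For a vector field $X$, let $X^j\colon\Lambda\to\R$ be the coefficient of $e_j$ in the decomposition of $X$. We call a tuple $\mathbf X=(X_1,\dots,X_k)$ of $C^1$ vector fields on $M$ \emph{transverse} if
\begin{equation}\label{Eq:transverse}
X_j^j>\sum_{l\ne j}|X_l^j|\quad\text{on $\Lambda$, for } j=1,\dots,k.
\end{equation}
This condition does not depend on the metric. It holds if each $X_j$ is close to $e_j$ on $\Lambda$, so $C^\infty$ transverse tuples always exist. For $k=1$ it says that $X_1$ is positively transverse to $E^s\oplus E^u$. For $\tau\in\R^k$, put $|\tau|=\max_j|\tau_j|$ and
\[
f_\tau=\big(\text{time-one map of }\tau_1X_1+\dots+\tau_kX_k\big)\circ f .
\]
If $f$ and $\mathbf X$ are $C^r$, then $f_\tau\to f$ in the $C^r$-topology as $\tau\to0$.

\begin{theoremalph}\label{Thm:main}
Let $f\in\diff^1(M)$, let $\Lambda$ be a chain convex set with an oriented splitting, and let $\mathbf X$ be transverse. There are $\eps_0,L>0$ such that, for every $\eps\le\eps_0$, every $n\ge1$ and every $\eps$-pseudo orbit $x_0,\dots,x_n$ with $x_0,x_n\in\Lambda$, there exist $\tau\in\R^k$ and $z\in M$ with
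\[
|\tau|+d(z,x_0)+d(f_\tau^n(z),x_n)\le L\eps .
\]
If $x_n=x_0$, one can also require $f^n_\tau(z)=z$.

In particular, if $f\in\diff^r(M)$ and $x,y\in\Lambda$ satisfy $x\dashv y$, then every $C^r$-neighborhood of $f$ contains a diffeomorphism $g$ with $g^n(x)=y$ for some $n\ge1$. Thus every point of $\CR(f)\cap\Lambda$ is $C^r$-closable.
\end{theoremalph}

\begin{remark}
The main theorem of~\cite{SW} follows from the case $\Lambda=M$, $k=1$. Already this case is new without coherence: it covers the incoherent examples of~\cite{HHU,BGHP}, after passing to a double cover and an iterate if necessary. For $k\ge2$ we know of no earlier $C^r$-closing lemma with $r\geq 2$ in this generality, even for non-wandering points. The order $\eps$ of the bound is optimal, as the pseudo orbit $x_i=i\eps$, $0\le i\le 1/(4\eps)$, of the identity of $\R/\Z$ shows. The theorem does not claim that the intermediate points are shadowed.
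\end{remark}

The same method connects invariant manifolds. For a hyperbolic periodic point $p$, let $\cO(p)$ be its orbit, and let $p_g$ and $p_\tau$ be its continuations for $g$ and $f_\tau$. Invariant manifolds of a continuation are taken for the perturbed map.

\begin{theoremalph}\label{Thm:manifolds}
Under the hypotheses of Theorem~\ref{Thm:main}, let $p,q\in\Lambda$ be hyperbolic periodic points, let $x\in\Lambda$, and let $U$ be a neighborhood of $x$. In each case below, the conclusion holds for some arbitrarily small $\tau$.
\begin{enumerate}
\item If $p\dashv x$, then $W^u(\cO(p_\tau))$ meets $U$. If $x\dashv q$, then $W^s(\cO(q_\tau))$ meets $U$.
\item If $p\dashv q$, then $W^u(\cO(p_\tau))$ meets $W^s(\cO(q_\tau))$.
\item If $x\in\overline{W^u(\cO(p))}\cap\overline{W^s(\cO(q))}$, then $W^u(\cO(p_\tau))\cap W^s(\cO(q_\tau))$ meets $U$.
\end{enumerate}
\end{theoremalph}

The \emph{homoclinic class} $H(p)$ is the closure of the set of transverse intersection points of $W^u(\cO(p))$ and $W^s(\cO(p))$. Two hyperbolic periodic orbits form a \emph{heterodimensional cycle} if their stable dimensions differ and the unstable manifold of each meets the stable manifold of the other.

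\begin{corollaryalph}\label{Cor:generic}
For each $r$ there is a dense $G_\delta$ set $\mathcal R\subset\diff^r(M)$ such that the following hold for every $f\in\mathcal R$ and every chain convex set $\Lambda$ with an oriented splitting.
\begin{enumerate}
\item For $x,y\in\Lambda$, the relations $x\dashv y$ and $x\prec y$ are equivalent.
\item $\CR(f)\cap\Lambda\subset\overline{\per(f)}$.
\item Every periodic point $p\in\Lambda$ is hyperbolic, and $C(p)=H(p)$.
\item If periodic points $p,q\in\Lambda$ have the same chain recurrence class and different stable dimensions, then $\cO(p_g)$ and $\cO(q_g)$ form a heterodimensional cycle for some $g$ arbitrarily $C^r$-close to $f$.
\item If $\Lambda=M$ and $f$ is chain transitive, then $f$ is topologically mixing.
\end{enumerate}
\end{corollaryalph}

For $r=1$ these properties hold without any splitting~\cite{BC,ABCDW,AC}. Shi and Wang~\cite{SW} ask whether their generic results extend to all partially hyperbolic diffeomorphisms with one-dimensional center. Items 1, 2 and 5 answer this when the center has an invariant orientation. Genericity is needed in item 5, by~\cite{GS2}. In the $C^1$-topology, with one-dimensional center, Crovisier and Potrie~\cite{CP} recently obtained mixing on an open and dense subset of the robustly chain transitive systems; we make no claim of openness.

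Without an orientation we prove the following.

\begin{theoremalph}\label{Thm:flip}
Let $C$ be a chain recurrence class of $f\in\diff^1(M)$ with a splitting $E^s\oplus E^c\oplus E^u$, $\dim E^c=1$, that satisfies \emph{(a)} but not \emph{(b)}. Then every connected component of $C$ meets $\overline{\per(f)}$.
\end{theoremalph}

\begin{remark}
The statement one would most like is the last part of Theorem~\ref{Thm:main} without hypothesis~(b). We neither prove nor disprove it. For closing in a partially hyperbolic diffeomorphism with one-dimensional center, Theorems~\ref{Thm:main} and~\ref{Thm:flip} together with~\cite{GS} leave one case open: a wandering point on a nondegenerate continuum inside a class that fails~(b).

The first part of Theorem~\ref{Thm:main} is false without (b), for any choice of vector fields. Take $f(t)=-t$ on $\R/\Z$, $\eps=1/(4n)$ and $x_i=(-1)^ii\eps$, so that $x_n=\pm1/4$. A map $g$ within $C^1$-distance $L\eps$ of $f$ has a fixed point within $L\eps$ of $0$, and $g^n$ is $e^{L/4}$-Lipschitz. Hence $g^n([-L\eps,L\eps])$ stays within $O(\eps)$ of $0$.
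\end{remark}

The idea of composing $f$ with a flow transverse to $E^s\oplus E^u$ comes from~\cite{GS,SW}. The use of orientation reversing returns to find periodic points is also in~\cite{GS}. We pass from a linear estimate to a nonlinear statement by minimizing a penalized error, a standard device associated with Ekeland's principle~\cite{Ekeland}.

\section{Linearized equations along pseudo orbits}\label{Section:linear}

The plan of the proof is as follows.
\begin{itemize}
\item We regard the parameter $\tau$ and all points of the pseudo orbit as unknowns, subject to conditions at the two ends (Section~\ref{Section:setting}).
\item After linearization, each center line gives one scalar obstruction to correcting the jumps. By (b), it is an average with positive weights, so~\eqref{Eq:transverse} lets us cancel it at a cost independent of the length (Sections~\ref{Section:model} and~\ref{Section:manifold}). The intermediate points may have to move very fast, and we do not estimate them.
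\item In Section~\ref{Section:proofs} we minimize the largest jump plus a small multiple of the cost. The linear estimate shows that a minimizer has no jump.
\end{itemize}

\subsection{Settings and boundary conditions}\label{Section:setting}

Fix $f$, $\Lambda$ and $\mathbf X$ as in Theorem~\ref{Thm:main}. By~\cite{Gourmelon} there is a smooth metric for which the inequalities in (a) hold with $N=1$ and with some constant less than $1$ in place of $\frac12$. We use this metric; the change only affects constants.

\begin{lemma}\label{Lem:local}
For each $\rho>0$ there is $\delta>0$ such that every $\delta$-pseudo orbit with both ends $\delta$-close to $\Lambda$ lies in the $\rho$-neighborhood of $\Lambda$.
\end{lemma}

\begin{proof}
Otherwise there are pseudo orbits with jumps tending to $0$, whose ends converge to points $x,y\in\Lambda$, and which contain points converging to some $z\notin\Lambda$. Replacing these three points by their limits changes the jumps by amounts tending to $0$. So $x\dashv z\dashv y$, contrary to chain convexity.
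\end{proof}

Let $p$ be a hyperbolic periodic point. We recall the unstable manifold theorem with parameters, in the form given by Irwin's method~\cite{Irwin}. In charts along $\cO(p)$, the equations $z_{i+1}=f_\tau(z_i)$, $i<0$, define the zero set of a $C^1$ map on an open subset of $\R^k\times\ell^\infty$. At $(0,(f^i(p))_{i\le0})$, its derivative with respect to $(z_i)$ is onto and has finite-dimensional kernel. Near this point the zero set is therefore a $C^1$ manifold, and $(\tau,(z_i))\mapsto(\tau,z_0)$ embeds it in $\R^k\times M$. The image $\cW^u(p)$ projects submersively to $\R^k$ and has these properties:
\begin{itemize}
\item[(W1)] its slice at $\tau$ lies in $W^u(p_\tau)$, and its slice at $0$ is a local unstable manifold of $p$;
\item[(W2)] $\sup_{i\le0}d(f_\tau^i(z_0),f^i(p))\to0$ as $(\tau,z_0)\to(0,p)$ in $\cW^u(p)$;
\item[(W3)] $(\theta,v_0)$ is tangent to $\cW^u(p)$ at $(\tau,z_0)$ if and only if the sequence $(v_i)_{i\le0}$ determined by $v_{i+1}=Df_\tau(z_i)v_i+\partial_\tau f_\tau(z_i)\theta$, $z_i=f^i_\tau(z_0)$, is bounded.
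\end{itemize}
Forward orbits define $\cW^s(p)$ in the same way.

A \emph{boundary condition} consists of points $x,y\in\Lambda$ and a submanifold $\cN\ni(0,x,y)$ of $\R^k\times M\times M$ of one of two kinds.
\begin{itemize}
\item \emph{Closed:} $x=y$ and $\cN=\{(\tau,z,z')\colon z=z'\}$.
\item \emph{Separated:} each end is declared \emph{free} or \emph{pinned}. The left end may be pinned only if $x$ is hyperbolic periodic, and this imposes $(\tau,z)\in\cW^u(x)$. The right end may be pinned only if $y$ is hyperbolic periodic, and this imposes $(\tau,z')\in\cW^s(y)$. A free end imposes nothing, and $\cN$ is the set of triples $(\tau,z,z')$ satisfying the imposed conditions.
\end{itemize}
A \emph{configuration} of length $n\geq1$ is a tuple $(\tau,z_0,\dots,z_n)$ with $(\tau,z_0,z_n)\in\cN$. Its largest jump and its cost are
\[
J=\max_{0\le i<n}d(f_\tau(z_i),z_{i+1}),\qquad P=|\tau|+d(z_0,x)+d(z_n,y).
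\]
When $J$ is less than the injectivity radius, let $\Pi_i$ be parallel transport from $f_\tau(z_i)$ to $z_{i+1}$ along the shortest geodesic. Given $w_i\in T_{z_{i+1}}M$, we want to solve
\begin{equation}\label{Eq:linearized}
v_{i+1}=\Pi_i\big(Df_\tau(z_i)v_i+\partial_\tau f_\tau(z_i)\theta\big)+w_i,\qquad 0\le i<n,
\end{equation}
for $\theta\in\R^k$ and $v_i\in T_{z_i}M$.

\subsection{Model sequences}\label{Section:model}

Let $V=V^s\oplus\R\oplus\dots\oplus\R\oplus V^u$ have $k$ middle blocks, where $V^s,V^u$ are Euclidean spaces of the dimensions of $E^s,E^u$. Give $V$ the maximum of the norms of the blocks. A \emph{model sequence} with constants $\lambda\in(0,1)$, $C\ge1$, $b>0$ consists of linear maps $D_i\colon V\to V$ and $B_i\colon\R^k\to V$, $i\in\Z$, such that:
\begin{itemize}
\item[(M1)] $D_i=\operatorname{diag}(D_i^s,a_i^1,\dots,a_i^k,D_i^u)$ with $\|D_i^{\pm1}\|\le C$, $\|D_i^s\|\le\lambda$, $\|(D_i^u)^{-1}\|\le\lambda$, and $\|E\|\,\|F^{-1}\|\le\lambda$ whenever the diagonal block $E$ of $D_i$ precedes the diagonal block $F$;
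\item[(M2)] $a_i^j>0$, $\|B_i\|\le C$, and the middle $k\times k$ part $(b_i^{jl})$ of $B_i$ satisfies $b_i^{jj}-\sum_{l\ne j}|b_i^{jl}|\ge b$ for all $j$.
\end{itemize}

The first lemma is the usual persistence of a dominated splitting.

\begin{lemma}\label{Lem:diagonal}
There are $\eta_0,C_0>0$, depending only on $\lambda$, $C$ and $\dim V$, with the following property. If $(D_i)$ satisfies \emph{(M1)} and $\sup_i\|A_i-D_i\|\le\eta\le\eta_0$, then there are invertible $H_i$ with $\|H_i-\id\|\le C_0\eta$ such that every $H_{i+1}^{-1}A_iH_i$ is block diagonal. If $(A_i,D_i)$ is $n$-periodic, so is $(H_i)$.
\end{lemma}

\begin{proof}
Put $R_i=A_i-D_i$, and write $[\,\cdot\,]_d$ and $[\,\cdot\,]_o$ for the diagonal and off-diagonal blocks of a map. We seek $H_i=\id+Q_i$ with $[Q_i]_d=0$ and $A_iH_i=H_{i+1}(D_i+[R_iH_i]_d)$. This is equivalent to
\[
Q_{i+1}-D_iQ_iD_i^{-1}=\big([R_iH_i]_o-Q_{i+1}[R_iH_i]_d\big)D_i^{-1}.
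\]
By (M1), conjugation by $D_i$ contracts the blocks above the diagonal by $\lambda$, and its inverse contracts those below by $\lambda$. Summing geometric series shows that the left side is an invertible operator on bounded off-diagonal sequences, with uniformly bounded inverse. On the unit ball, the right side has size $O(\eta)$ and Lipschitz constant $O(\eta)$. The contraction principle gives a unique solution in this ball, of size $O(\eta)$. Uniqueness gives periodicity.
\end{proof}

We call a model sequence \emph{hyperbolic} on a half line of $\Z$ if each index $j$ is either \emph{contracting} or \emph{expanding} there. This means that every product of $t$ consecutive numbers $a_i^j$ on the half line is at most $C\lambda^t$, respectively at least $C^{-1}\lambda^{-t}$.

\begin{lemma}\label{Lem:control}
Let $(D_i,B_i)$ be a model sequence and $n\ge1$. Mark none, one or both of the half lines $\{i<0\}$ and $\{i\ge n\}$, and assume hyperbolicity on each marked one. There is $K_0=K_0(\lambda,C,b)$ such that, for every bounded sequence $w=(w_i)$ in $V$, the equation
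\[
v_{i+1}=D_iv_i+B_i\theta+w_i,\qquad i\in\Z,
\]
has a solution $(\theta,v)$ with the following properties, where $\|w\|=\sup_i|w_i|$.
\begin{enumerate}
\item $|\theta|+|v_0|+|v_n|\le K_0\|w\|$, and $v$ is bounded on each marked half line.
\item If no half line is marked and $(D_i,B_i,w_i)$ is $n$-periodic, then $v_0=v_n$.
\item If $0\le m<n$ and $w_i=0$ for all $i\ne m$, then $|v_{m+1}|\le K_0\|w\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m$ be the index in item 3, or $m=0$ if that item does not apply. Write $u_i=B_i\theta+w_i$. Define positive weights by $\omega^j_m=1$ and $\omega^j_{i-1}=a_i^j\omega^j_i$. The $j$-th center equation becomes
\begin{equation}\label{Eq:telescope}
\omega_i^jv_{i+1}^j-\omega_{i-1}^jv_i^j=\omega_i^ju_i^j .
\end{equation}
Put $\alpha_j=-\infty$ if $\{i<0\}$ is marked and $j$ is contracting there, and $\alpha_j=0$ otherwise. Put $\beta_j=+\infty$ if $\{i\ge n\}$ is marked and $j$ is expanding there, and $\beta_j=n$ otherwise. The weights decay exponentially on the infinite parts of $[\alpha_j,\beta_j)$, so $\Omega_j=\sum_{\alpha_j\le i<\beta_j}\omega_i^j$ is finite.

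\paragraph{The parameter}
We choose $\theta$ so that
\begin{equation}\label{Eq:balance}
\sum_{\alpha_j\le i<\beta_j}\omega_i^ju_i^j=0,\qquad j=1,\dots,k .
\end{equation}
Dividing the $j$-th equation by $\Omega_j$ gives a system $\bar B\theta=-\bar w$. The $j$-th row of $\bar B$ is a convex combination of the rows $(b_i^{jl})_l$, so $\bar b^{jj}-\sum_{l\ne j}|\bar b^{jl}|\ge b$. Looking at an index with $|\theta_j|=|\theta|$, we get $|\bar B\theta|\ge b|\theta|$. Thus the system has a unique solution, and
\begin{equation}\label{Eq:theta}
|\theta|\le|\bar w|/b\le\|w\|/b,\qquad \|u\|\le(1+C/b)\|w\| .
\end{equation}

\paragraph{The vectors}
Let $v^s$ and $v^u$ be the unique bounded solutions on $\Z$ of their equations. They are bounded by $\|u\|/(1-\lambda)$, and they are $n$-periodic if the data are. For integers $i$ with $\alpha_j\le i\le\beta_j$, define $v^j_i$ by
\begin{equation}\label{Eq:center}
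\omega_{i-1}^jv_i^j=\sum_{\alpha_j\le t<i}\omega_t^ju_t^j=-\sum_{i\le t<\beta_j}\omega_t^ju_t^j .
\end{equation}
The two sums agree by~\eqref{Eq:balance}. Extend $v^j$ to $\Z$ by~\eqref{Eq:telescope}.

If $\alpha_j=-\infty$, the first sum gives $|v_i^j|\le C\|u\|/(1-\lambda)$ for $i\le0$. If $\alpha_j=0$, then $v_0^j=0$. If in this second case $\{i<0\}$ is marked, then $j$ is expanding there, so the backward solution is bounded. The right end is symmetric, using the second sum. This proves items 1 and 2.

\paragraph{A single jump}
In the situation of item 3 we have $\bar w^j=w_m^j/\Omega_j$, so~\eqref{Eq:theta} improves to
\begin{equation}\label{Eq:theta2}
|\theta|\le\frac{\|w\|}{b\min_l\Omega_l}.
\end{equation}
Let $\Omega_j^-$ and $\Omega_j^+$ be the parts of the sum $\Omega_j$ with $i\le m$ and $i>m$. The two formulas in~\eqref{Eq:center} give
\begin{equation}\label{Eq:marked}
|v_{m+1}^j|\le\|w\|+C|\theta|\min\{\Omega_j^-,\Omega_j^+\}.
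\end{equation}
With $C_1=1+C^2/(1-\lambda)$, the decay on the infinite parts yields
\[
\Omega_j^-\le C_1\sum_{i=0}^m\omega_i^j,\qquad \Omega_j^+\le C_1\sum_{i=m}^{n-1}\omega_i^j .
\]
Domination gives $a_i^1\le\dots\le a_i^k$. Hence $\omega_i^j\le\omega_i^l$ if $i\le m$ and $l\ge j$, and also if $i\ge m$ and $l\le j$. It follows that $\min\{\Omega_j^-,\Omega_j^+\}\le C_1\Omega_l$ for \emph{every} $l$. Now~\eqref{Eq:theta2} and~\eqref{Eq:marked} give $|v_{m+1}^j|\le(1+CC_1/b)\|w\|$.
\end{proof}

\subsection{Solving the equation on the manifold}\label{Section:manifold}

\begin{proposition}\label{Prop:linear}
For each boundary condition there are $\delta>0$ and $K\ge1$, depending on it only through its pinned ends, with the following property. For every configuration of any length $n$ with $J+P\le\delta$, and all $w_i$ with $\|w_i\|\le1$, equation~\eqref{Eq:linearized} has a solution such that $(\theta,v_0,v_n)$ is tangent to $\cN$ and
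\[
|\theta|+\|v_0\|+\|v_n\|\le K .
\]
If the boundary condition is separated and $w_i=0$ for all $i\ne m$, the term $\|v_{m+1}\|$ can be added to the left side.
\end{proposition}

\begin{proof}
A \emph{frame} at $z\in\Lambda$ is an isomorphism $T_zM\to V$ that maps $E^s,E^u$ isometrically to $V^s,V^u$ and maps $e_j$ to the $j$-th middle basis vector. The set of all frames is compact. If $\iota$ and $\iota'$ are frames at $z$ and $f(z)$, then the pair
\begin{equation}\label{Eq:pair}
\big(\iota'\,Df(z)\,\iota^{-1},\ \iota'\,\mathbf X(f(z))\big)
\end{equation}
satisfies (M1) and (M2) with uniform constants, by (a), (b) and~\eqref{Eq:transverse}. For every $z$ near $\Lambda$, fix an isomorphism $\iota_z\colon T_zM\to V$ given by parallel transport to a nearest point of $\Lambda$ followed by a frame. The maps $\iota_z^{\pm1}$ are uniformly bounded. They need not depend continuously on $z$.

Consider a configuration with $J+P\le\delta$. The $z_i$ form an $O(\delta)$-pseudo orbit of $f$, so Lemma~\ref{Lem:local} puts them as close to $\Lambda$ as we wish. At each pinned end, prolong the sequence by its $f_\tau$-orbit, with $\Pi_i=\id$, and mark the corresponding half line. Whenever $z_i$ and $z_{i+1}$ are defined, put
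\[
A_i=\iota_{z_{i+1}}\Pi_i\,Df_\tau(z_i)\,\iota_{z_i}^{-1},\qquad G_i=\iota_{z_{i+1}}\Pi_i\,\partial_\tau f_\tau(z_i).
\]
For the other $i\in\Z$, copy the pair with index $i\bmod n$.

At $\tau=0$ we have $\partial_\tau f_\tau(z)=\mathbf X(f(z))$. By compactness and (W2), every $(A_i,G_i)$ is close to a pair of the form~\eqref{Eq:pair}, with an error that tends to $0$ with $\delta$, uniformly in $i$, $n$ and the configuration. Apply Lemma~\ref{Lem:diagonal} to $A_i$ and its block diagonal part. For small $\delta$,
\[
D_i=H_{i+1}^{-1}A_iH_i,\qquad B_i=H_{i+1}^{-1}G_i
\]
is a model sequence with uniform constants.

On a marked half line, (W2) shows that $a_i^j$ is uniformly close to $\|Df|_{E^c_j}\|$ at the corresponding point of the periodic orbit. The product of these norms over a period is not $1$. So the model sequence is hyperbolic there, once $\delta$, $\lambda$ and $C$ are adjusted in terms of that periodic orbit.

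Apply Lemma~\ref{Lem:control} to the vectors $H_{i+1}^{-1}\iota_{z_{i+1}}w_i$. We extend them periodically in the closed case and by zero in the separated case. If $(\theta,\tilde v)$ is the solution, then $\theta$ and $v_i=\iota_{z_i}^{-1}H_i\tilde v_i$ solve~\eqref{Eq:linearized} with the required bounds. In the closed case $\iota_{z_0}=\iota_{z_n}$, $H_0=H_n$ and $\tilde v_0=\tilde v_n$, so $v_0=v_n$. At a pinned end, tangency follows from (W3).
\end{proof}

We decrease $\delta$ so that it is less than the injectivity radius and $\cN\cap\{P\le\delta\}$ is compact. The second requirement matters only at pinned ends.

\section{Proofs of the main results}\label{Section:proofs}

\subsection{Removing all the jumps}

\begin{lemma}\label{Lem:descent}
Consider a configuration with $J$ positive and less than the injectivity radius. Let $w_i$ be the unit vector at $z_{i+1}$ pointing along the shortest geodesic to $f_\tau(z_i)$, or $w_i=0$ if these points coincide. If a $C^1$ curve of configurations starts at the given one with velocity $(\theta,v)$ solving~\eqref{Eq:linearized}, then $J(s)=J(0)-s+o(s)$ as $s\to0^+$.
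\end{lemma}

\begin{proof}
If the $i$-th jump is positive, the first variation formula shows that its derivative is
\[
\big\langle-w_i,\ v_{i+1}-\Pi_i\big(Df_\tau(z_i)v_i+\partial_\tau f_\tau(z_i)\theta\big)\big\rangle=-1 .
\]
If it is zero, its two endpoints move with the same velocity, so it is $o(s)$. There are finitely many jumps, and the largest is positive.
\end{proof}

\begin{proposition}\label{Prop:remove}
Fix a boundary condition, and let $\delta,K$ be as in Section~\ref{Section:manifold}. Let $\eps\le\delta/(2K)$.
\begin{enumerate}
\item If some configuration satisfies $J+P/(2K)\le\eps$, then some configuration of the same length satisfies $J=0$ and $P\le2K\eps$.
\item Suppose that the boundary condition is separated and that the given configuration jumps only at the index $m$. Then item 1 also holds with $P$ replaced by $P+d(z_{m+1},x_*)$, for any fixed $x_*\in M$.
\end{enumerate}
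\end{proposition}

\begin{proof}
Put $\Phi=J+P/(2K)$. Among configurations of the given length, the set $\{\Phi\le\eps\}$ is nonempty and compact, and $J+P\le2K\eps\le\delta$ on it. Take a point of this set where $\Phi$ is minimal, and suppose that $J>0$ there.

Apply Proposition~\ref{Prop:linear} to the vectors $w_i$ of Lemma~\ref{Lem:descent}. Since $(\theta,v_0,v_n)$ is tangent to $\cN$, the solution is the velocity of a $C^1$ curve of configurations. Along this curve $P(s)\le P(0)+Ks+o(s)$ by the triangle inequality. Hence
\[
\Phi(s)\le\Phi(0)-s/2+o(s),
\]
which contradicts minimality. So $J=0$, and $P\le2K\eps$.

For item 2, use the modified $P$ and minimize only over configurations with no jump outside the index $m$. These are parameterized by $\cN$, through
\[
z_i=f_\tau^i(z_0)\quad(i\le m),\qquad z_i=f_\tau^{i-n}(z_n)\quad(i>m).
\]
Now $w_i=0$ for $i\ne m$. By~\eqref{Eq:linearized}, a curve in $\cN$ with velocity $(\theta,v_0,v_n)$ therefore induces a curve of such configurations with velocity $(\theta,v)$. The last sentence of Proposition~\ref{Prop:linear} controls the added term, and the same contradiction follows.
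\end{proof}

\subsection{Proof of Theorem~\ref{Thm:main}}

\begin{proof}
Take $x=x_0$ and $y=x_n$. Use two free ends if $x\neq y$, and the closed condition if $x=y$. No end is pinned, so $\delta$ and $K$ depend only on $f$, $\Lambda$ and $\mathbf X$. Put $L=2K$ and $\eps_0=\delta/L$. The configuration $(0,x_0,\dots,x_n)$ has $P=0$ and $J\le\eps$. Proposition~\ref{Prop:remove} gives an orbit segment $z_0,\dots,z_n$ of $f_\tau$ with $P\le L\eps$, which is closed if $x=y$. This proves the first part.

For the second part, choose $\mathbf X$ of class $C^\infty$ and let $\eps\to0$. We get $\tau\to0$, $z\to x$ and $z'=f_\tau^n(z)\to y$, with $z'=z$ if $x=y$. In fixed charts around $x$ and $y$, cut-off translations give diffeomorphisms $h$ with $h(z)=x$, $h(z')=y$ and $h\to\id$ in the $C^\infty$-topology. Then $g=h\circ f_\tau\circ h^{-1}$ tends to $f$ in the $C^r$-topology, and $g^n(x)=y$.
\end{proof}

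\subsection{Proof of Theorem~\ref{Thm:manifolds}}\label{Section:proofB}

\begin{proof}
For the first statement of item 1, pin the left end at $p$ and leave the right end free at $x$. Apply Proposition~\ref{Prop:remove} to an $\eps$-pseudo orbit of length $n$ from $p$ to $x$. By (W1), we obtain $\tau$ and a point
\begin{equation}\label{Eq:length}
z_n\in W^u(f_\tau^n(p_\tau))\quad\text{with}\quad|\tau|+d(z_n,x)\le2K\eps .
\end{equation}
For the second statement, leave the left end free at $x$ and pin the right end at $q$. For item 2, pin the ends at $p$ and $q$.

For item 3, again pin the ends at $p$ and $q$, and let $x_*=x$. Choose $z^-\in W^u(\cO(p))$ and $z^+\in W^s(\cO(q))$ within $\eps$ of $x$. Choose $n>m\geq 0$ so that $f^{-m-1}(z^-)$ and $f^{n-m-1}(z^+)$ lie in the local unstable manifold of $p$ and the local stable manifold of $q$, within $\eps$ of $p$ and $q$ respectively. Put $\tau=0$ and
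\[
z_i=f^{i-m-1}(z^-)\quad(0\le i\le m),\qquad z_i=f^{i-m-1}(z^+)\quad(m<i\le n).
\]
This configuration jumps only at $m$, with $J\le2\eps$ and $P+d(z_{m+1},x)\le3\eps$. Item 2 of Proposition~\ref{Prop:remove} gives a parameter $\tau$ and a point of $W^u(\cO(p_\tau))\cap W^s(\cO(q_\tau))$ such that $|\tau|$ and the distance from this point to $x$ are $O(\eps)$. Let $\eps\to0$.
\end{proof}

\subsection{Proof of Corollary~\ref{Cor:generic}}

The deductions are Baire arguments like those in~\cite{BC,ABCDW,AC}. We use two standard $C^r$-small perturbations, each obtained by changing the derivative at one point of an isolated piece of orbit while keeping the orbit. First, a periodic point can be made hyperbolic. Second, a non-periodic intersection of invariant manifolds of hyperbolic periodic orbits can be made transverse if their dimensions add up to at least $\dim M$.

\begin{proof}
Since $\diff^r(M)\times M$ is second countable, countably many local continuations $g\mapsto p_g$ account for all hyperbolic periodic points of all diffeomorphisms. Let $U,V$ range over a countable basis of $M$, and let $p_g,q_g$ range over these continuations. Each of the following conditions on $g$ defines an open set:
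\begin{itemize}
\item[(i)] $g^n(U)$ meets $V$ for some $n\ge1$;
\item[(ii)] $U$ contains a hyperbolic periodic point of $g$;
\item[(iii)] $U$ meets a specified one of $W^u(p_g)$, $W^s(p_g)$, $W^u(\cO(p_g))$, $W^s(\cO(p_g))$, $H(p_g)$;
\item[(iv)] $p_g$ and $q_g$ lie in different chain recurrence classes.
\end{itemize}
Let $\mathcal R$ consist of the diffeomorphisms that lie on the boundary of none of these open sets and have only hyperbolic periodic points. By the Baire and Kupka--Smale theorems, $\mathcal R$ is a dense $G_\delta$ set. If $f\in\mathcal R$ is a $C^r$-limit of diffeomorphisms satisfying one of the conditions, then $f$ satisfies it too. Fix $f\in\mathcal R$, a set $\Lambda$ as in the statement, and a $C^\infty$ transverse tuple.

Items 1 and 2 follow from Theorem~\ref{Thm:main} and conditions (i) and (ii). The implication from $x\prec y$ to $x\dashv y$ always holds.

For item 3, we always have $\cO(p)\subset H(p)\subset C(p)$. Let $x\in C(p)\setminus\cO(p)$; then $x\in\Lambda$ by chain convexity. Item 1 of Theorem~\ref{Thm:manifolds} and (iii) show that $x$ lies in the closures of both $W^u(\cO(p))$ and $W^s(\cO(p))$. Item 3 of that theorem creates a homoclinic point arbitrarily near $x$, which we can make transverse. By (iii), every neighborhood of $x$ meets $H(p)$, so $x\in H(p)$.

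For item 4, assume that $p$ has the larger stable dimension. By (iv), $C(p_g)=C(q_g)$ for all $g$ in a neighborhood $\mathcal U$ of $f$. The class $C(p_g)$ is upper semicontinuous in $g$. Splittings with property (a) persist on nearby invariant sets of nearby maps~\cite[Appendix B]{BDV}, and so do their invariant orientations, by continuity. Shrinking $\mathcal U$, we may thus assume that $C(p_g)$ has an oriented splitting for all $g\in\mathcal U$. Item 2 of Theorem~\ref{Thm:manifolds} creates an intersection of $W^u(\cO(q_g))$ and $W^s(\cO(p_g))$. We make it transverse, so that it persists on a nonempty open set $\mathcal U'\subset\mathcal U$. Applying the same item to a map in $\mathcal U'$ creates the opposite connection within $\mathcal U'$.

For item 5, item 2 provides a periodic point $p$, say of period $\ell$. We have $\CR(f^\ell)=\CR(f)=M$ and $M$ is connected, so $f^\ell$ is chain transitive. Hence $p$ is joined to every point by arbitrarily fine pseudo orbits of $f$ whose lengths are multiples of $\ell$. By~\eqref{Eq:length} and (iii), $W^u(p)$ is dense. Likewise $W^s(p)$ is dense. Let $U,V$ be nonempty open sets. Then $U$ meets $W^s(p)$, and each $f^{-i}(V)$, $0\le i<\ell$, meets $W^u(p)$. By the inclination lemma, $f^{t\ell}(U)$ meets all these sets $f^{-i}(V)$ for every large $t$. So $f$ is topologically mixing.
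\end{proof}

\subsection{Proof of Theorem~\ref{Thm:flip}}

\begin{proof}
Lemma~\ref{Lem:local} applies to $C$. Extend the splitting continuously to a neighborhood of $C$. Suppose that $z,z'$ are near $C$ and $d(f(z),z')$ is small. Composing $Df(z)$, parallel transport and projection gives an isomorphism $E^c_z\to E^c_{z'}$ that depends continuously on $(z,z')$. Orientations can therefore be transported along fine pseudo orbits near $C$. A closed one either preserves or reverses the orientation, and this alternative is locally constant.

Fix $x\in C$ and a small $\eps>0$. We claim that some closed $\eps$-pseudo orbit starting at $x$ reverses the orientation. Otherwise, orient $E^c_x$ and transport this orientation to each $z\in C$ along a pseudo orbit with jumps less than $\eps$. The result does not depend on the path, because two such paths can be closed by the same path from $z$ to $x$. It is continuous in $z$, because the last point of a path can be moved slightly. It is invariant, because $f(z)$ can be appended. This would give (b), so the claim holds.

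Let $n$ be the length of this pseudo orbit. Let $Z$ be its connected component in the compact set of all closed $\eps$-pseudo orbits of length $n$ in $M$. The initial points of the elements of $Z$ form a continuum $Z_\eps\ni x$. If $z,z'\in Z_\eps$ and $d(z,z')\le\eps$, then changing the last point of a closed pseudo orbit at $z$ gives a $2\eps$-pseudo orbit from $z$ to $z'$. Since $Z_\eps$ is connected, every element of $Z$ is part of a $2\eps$-pseudo orbit from $x$ to $x$. By Lemma~\ref{Lem:local}, all elements of $Z$ lie uniformly near $C$. By connectedness, they all reverse the orientation.

Minimize $J$ on $Z$, keeping $\tau=0$, and suppose that the minimum is positive. Form the periodic sequence $A_i$ as in Proposition~\ref{Prop:linear}, now allowing either unit vector of $E^c$ in a frame. Lemma~\ref{Lem:diagonal} uses only (M1), so it makes this sequence block diagonal. Over a period, the stable block contracts, the unstable block expands, and the center entry is negative. So $1$ is not an eigenvalue of the product, and~\eqref{Eq:linearized} has a solution with $\theta=0$ and $v_0=v_n$ for any $(w_i)$. Lemma~\ref{Lem:descent} then gives a curve of closed pseudo orbits along which $J$ drops below its initial value. This curve stays in $Z$, a contradiction.

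Thus $Z_\eps$ contains a periodic point of $f$. As $\eps\to0$, a subsequence of the continua $Z_\eps$ converges in the Hausdorff metric. The limit is a continuum in $C$ that contains $x$ and meets $\overline{\per(f)}$.
\end{proof}

\end{document}
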